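\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\Real}{\mathbb{R}}
\newcommand{\Int}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Disc}{\mathcal{D}}
\newcommand{\dist}{\mathop{\mathrm{dist}}\nolimits}
\newcommand{\tr}{\mathop{\mathrm{tr}}\nolimits}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{Assumption}{Assumption}

\begin{document}

\title{{\Large\textbf{One can hear the shape of a generic quantum ring}}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
The inverse spectral problem is considered for the Dirichlet Laplacian
in a ring, that is, a strip of constant width about a smooth closed planar curve.
We prove that any smooth planar domain isospectral to a sufficiently thin ring
is itself a ring of the same width and length.
If the curve belongs to a certain dense $G_\delta$ set,
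then for almost every small width the spectrum determines the ring
among all smooth planar domains.
No symmetry, convexity or analyticity is assumed of either domain.
Moreover, every thin ring with an axis of symmetry
is spectrally rigid among symmetric domains.
\medskip
\begin{itemize}
\item[\textbf{MSC2020:}] 58J53; 35R30; 81Q37; 34A55.
\item[\textbf{Keywords:}]
Quantum waveguides; Kac's problem; Dirichlet Laplacian; Hill operator.
\end{itemize}
\end{abstract}

\section{Introduction}

The theory of quantum waveguides describes how the curvature of a tube
affects the spectrum of its Dirichlet Laplacian.
This paper is about the converse question,
whether the spectrum determines the tube.
For tubes about closed planar curves,
this is an instance of Kac's problem of hearing the shape of a drum~\cite{Kac},
and we treat it in its strong form,
where the competing drum is an arbitrary smooth domain.

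Let $\Gamma:\Real/L\Int\to\Real^2$ be a smooth Jordan curve
parametrised by arc length, with unit normal~$N$ and signed curvature~$\kappa$.
The \emph{ring} of half-width~$a$ about~$\Gamma$ is
\begin{equation}\label{ring}
  \Omega_a(\Gamma):=\{\Gamma(s)+uN(s)\ |\ s\in\Real/L\Int,\ |u|<a\}.
\end{equation}
It is always understood that $a\|\kappa\|_\infty<1$
and that the parametrisation in~(\ref{ring}) is injective for $|u|\leq a$.
Two domains are \emph{isospectral} if their Dirichlet Laplacians
have the same eigenvalues with the same multiplicities.

With a ring we associate the Hill operator
\begin{equation}\label{Hill}
  -\frac{d^2}{d\xi^2}+Q \quad\text{on}\quad L^2(\Real/X\Int),
  \qquad
  Q:=\frac1{12}\Big(\frac{d\theta}{d\xi}\Big)^2-\frac{\sinh^2\theta}{4a^2},
\end{equation}
where $\tanh\theta=a\kappa$, $d\xi=ds/\cosh\theta$
and $X:=\int_0^L ds/\cosh\theta$.
It governs the longitudinal motion in very high transverse modes.
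As $a\to0$, its potential tends to the familiar $-\kappa^2/4$.

\begin{Theorem}\label{thm}
For every smooth Jordan curve~$\Gamma$ there exist $a_0>0$
and a set $Z\subset(0,a_0)$ of Lebesgue measure zero with the following properties.
Let $0<a<a_0$ and let $\tilde\Omega\subset\Real^2$ be any smooth bounded domain
isospectral to $\Omega_a(\Gamma)$.
\begin{itemize}
\item[\emph{(i)}]
$\tilde\Omega=\Omega_a(\tilde\Gamma)$
for a smooth Jordan curve~$\tilde\Gamma$ of the same length as~$\Gamma$.
\item[\emph{(ii)}]
If $a\notin Z$, the operators~\emph{(\ref{Hill})} of the two rings
have the same period and the same spectrum.
\item[\emph{(iii)}]
If $a\notin Z$ and $\Gamma$ satisfies Assumption~\ref{Ass} below,
then $\tilde\Gamma$ is congruent to~$\Gamma$.
\end{itemize}
Assumption~\ref{Ass} holds on a dense $G_\delta$ set of smooth Jordan curves.
Consequently, for a generic curve and almost every small width,
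the ring is determined by its spectrum among all smooth planar domains.
\end{Theorem}

For deformations which preserve a symmetry,
there are no exceptional curves or widths.

\begin{Theorem}\label{thm.rigid}
Let $\Gamma$ be any smooth Jordan curve symmetric about a line, and let $0<a<a_0$.
Let $\{\Omega^t\}_{t\in[0,1]}$ be a $C^\infty$-continuous family
of isospectral smooth domains, all symmetric about that line,
with $\Omega^0=\Omega_a(\Gamma)$.
Then all the $\Omega^t$ are congruent.
\end{Theorem}

The main point of Theorem~\ref{thm} is that it provides
an infinite-dimensional family of spectrally determined drums,
whose reference curves approximate any prescribed Jordan curve.
We do not know whether thinness, genericity or the set~$Z$ can be dispensed with.
In particular, part~(iii) says nothing about analytic curves.

That bending produces eigenvalues in infinite tubes was discovered
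by Exner and \v{S}eba~\cite{ES}, and was extended in~\cite{GJ,DE} and
by Chenaud, Duclos, Freitas and Krej\v{c}i\v{r}\'{\i}k~\cite{CDFK},
whose paper is our starting point.
In the inverse direction, Cardoulis and Cristofol~\cite{CC}
recovered the curvature of a strip
from an eigenvalue together with its eigenfunction.
Kac's question has a negative answer for polygons~\cite{GWW}
and is open for smooth planar domains.
To our knowledge, the examples in the literature
of determination among all smooth planar domains are very special.
They include discs, the extremal ovals of Watanabe~\cite{Wa} (see also~\cite{MM}),
and ellipses of small eccentricity, by a theorem of Hezari and Zelditch~\cite{HZ}.
Zelditch~\cite{Ze} proved that a generic analytic domain with an axis of symmetry
is determined within that class.
The counterpart of Theorem~\ref{thm.rigid} for symmetric domains close to a disc
is due to De Simoi, Kaloshin and Wei~\cite{DKW}, combined with~\cite{HZ}.

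The argument runs as follows.
Section~\ref{Sec.pre} derives~(\ref{Hill}) and constructs,
for each of its simple eigenvalues, approximate eigenvalues of the ring
as asymptotic series in the transverse quantum number.
In Section~\ref{Sec.width} we show that the distance between
the two boundary curves of~$\tilde\Omega$ can be heard, which gives part~(i).
For this we use a relative trace of the kind studied in~\cite{HSW,FS};
the positivity of its heat counterpart excludes cancellations in the wave trace.
In Section~\ref{Sec.count} we separate the approximate eigenvalues
from the rest of the spectrum by averaging over the width.
The variation of a parameter goes back to Hassell~\cite{Ha},
and Li and Zworski~\cite{LZ} combine it, as we do, with complexification.
The spectrum of~(\ref{Hill}) confines~$Q$ only to a torus,
in general of infinite dimension~\cite{MT}.
The missing information comes from the late terms of the asymptotic series
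(Section~\ref{Sec.late}), which for a generic curve reveal
pointwise values of the squared eigenfunctions of~(\ref{Hill}).
Sections~\ref{Sec.curv} and~\ref{Sec.sym} complete the proofs.

Throughout, smooth means~$C^\infty$ and domains are connected.
A tilde marks objects associated with~$\tilde\Omega$,
and $c,C$ are positive constants which may change from line to line.

\section{Preliminaries}\label{Sec.pre}

\subsection{The reference curve}

Let $\{C_m\}_{m\geq1}$ be the universal sequence
provided by Lemma~\ref{Lem.late} below.

\begin{Assumption}\label{Ass}
\rule{1ex}{0ex}
\begin{itemize}
\item[(i)] The zeros of~$\kappa$, if any, are simple.
\item[(ii)] All periodic and antiperiodic eigenvalues
of $-d^2/ds^2-\kappa^2/4$ on $[0,L]$ are simple.
\item[(iii)] For every non-empty open arc $I\subset\Real/L\Int$
there are infinitely many~$m$ with
\begin{equation}\label{conc}
  \int_I(\kappa^{(2m+1)})^2\,ds
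  > m\,C_m^2\Big(1+\int_{I^c}(\kappa^{(2m+1)})^2\,ds\Big).
\end{equation}
\end{itemize}
\end{Assumption}

\begin{Lemma}\label{Lem.generic}
Assumption~\ref{Ass} defines a dense $G_\delta$ subset
of the space of embeddings of the circle in~$\Real^2$ with the $C^\infty$ topology.
\end{Lemma}
\begin{proof}
By Baire's theorem, it suffices to write the assumption
as countably many open and dense conditions.
Condition~(i) is open, and it is dense by transversality.

Simplicity of the eigenvalue with a given index is an open condition.
To prove density, we may start from a curve which is not real-analytic.
Suppose that the eigenvalue is double,
with real orthonormal eigenfunctions $\varphi,\psi$.
By the implicit function theorem,
every smooth~$f$ orthogonal to~$1$ and to both coordinates of~$\Gamma$
is the variation of~$\kappa$ along a family of closed curves of length~$L$.
Some such~$f$ splits the eigenvalue to first order,
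unless both $\kappa\varphi\psi$ and $\kappa(\varphi^2-\psi^2)$
are affine functions of~$\Gamma$.
Since $\varphi$ and~$\psi$ have no common zero,
$\kappa$ would then be locally a rational function of $(\Gamma,\varphi,\psi)$.
This triple would solve an analytic system of ordinary differential equations,
so $\Gamma$ would be analytic, a contradiction.

In~(iii) it is enough to consider arcs with endpoints in~$L\mathbb{Q}$.
For such an arc and a given~$m_0$,
the validity of~(\ref{conc}) for some $m\geq m_0$ is an open condition.
Displace~$\Gamma$ along its normal by $k^{-2m-5/2}\chi(s)\cos ks$,
where $0\neq\chi\in C_0^\infty(I)$.
As $k\to\infty$, the displacement tends to zero in~$C^{2m+2}$,
the left-hand side of~(\ref{conc}) tends to infinity,
and the right-hand side stays bounded.
Since $m$ can be arbitrarily large, the condition is dense.
\end{proof}

\subsection{The Laplacian}

In the coordinates~(\ref{ring}) the metric is $h^2ds^2+du^2$,
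where $h:=1-\kappa(s)u$.
After conjugation by~$h^{1/2}$, as in~\cite{DE,CDFK},
the Dirichlet Laplacian becomes
\begin{equation}\label{H}
  H=-\partial_u^2+P,
  \qquad
  P:=P^\circ-\frac{\kappa^2}{4h^2},
  \qquad
  P^\circ:=-h^{-1/2}\partial_s\,h^{-1}\partial_s\,h^{-1/2},
\end{equation}
on $L^2\big((\Real/L\Int)\times(-a,a)\big)$,
with Dirichlet conditions at $u=\pm a$.

\subsection{The effective operator}

Let $T:=(2a)^{-1}\int_{-a}^aP\,du$, acting in $L^2(\Real/L\Int)$,
and put $F:=(1-a^2\kappa^2)^{-1}=\cosh^2\theta$.
The means over~$u$ of $h^{-2}$, $uh^{-3}$ and $u^2h^{-4}$
are $F$, $F_\kappa/2$ and $F_{\kappa\kappa}/6$.
Hence the quadratic form of~$T$ is
$$
  \int F\Big|\varphi'+\frac{F'}{4F}\varphi\Big|^2
  +\Big[\Big(\frac{F_{\kappa\kappa}}{24}-\frac{F_\kappa^2}{16F}\Big)\kappa'^2
  -\frac{\kappa^2F}4\Big]|\varphi|^2\ ds .
$$
The coefficient of~$\kappa'^2$ in the square bracket equals $a^2F^3/12$.
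Therefore the unitary substitution $y=F^{1/4}\varphi$, $d\xi=F^{-1/2}ds$
transforms~$T$ into~(\ref{Hill}).

\begin{Lemma}\label{Lem.theta}
If two smooth $X$-periodic functions $\theta,\tilde\theta$
give the same potential~$Q$ in~\emph{(\ref{Hill})}, with the same~$a$,
then $|\theta|=|\tilde\theta|$.
\end{Lemma}
\begin{proof}
Suppose that $|\tilde\theta|-|\theta|$ has a positive maximum at~$\xi_0$.
Then $|\tilde\theta|$ is smooth near~$\xi_0$ and
$|\tilde\theta(\xi)|-|\tilde\theta(\xi_0)|\leq|\theta(\xi)-\theta(\xi_0)|$,
so $|\tilde\theta_\xi(\xi_0)|\leq|\theta_\xi(\xi_0)|$.
This gives $\tilde Q(\xi_0)<Q(\xi_0)$, a contradiction.
The roles of $\theta$ and~$\tilde\theta$ can be exchanged.
\end{proof}

We need some classical facts about the equation $-y_{\xi\xi}+Qy=zy$.
Let $R(z)$ be its transfer matrix over $[0,X]$, acting on $(y,y_\xi)$,
and let $\Disc:=\tr R$.
Let $S(\xi,z)$ be the value at $\xi+X$
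of the solution with Cauchy data $(0,1)$ at~$\xi$.
For (H1) and (H2) see~\cite{Ea,MT}, and for (H3) see~\cite[Chap.~3]{PTr}.
\begin{itemize}
\item[(H1)]
The periodic eigenvalues $z_0<z_1\leq z_2<\dots$ satisfy
$z_{2k-1},z_{2k}=(2\pi k/X)^2+O(1)$, and they determine~$\Disc$.
The periodic and antiperiodic eigenvalues are the zeros
of $\Disc-2$ and $\Disc+2$ respectively, with multiplicities.
The lowest periodic eigenfunction has no zeros.
An eigenfunction of the lowest antiperiodic eigenvalue
has exactly one zero per period.
\item[(H2)]
The periodic and antiperiodic Green functions equal
$S/(\Disc-2)$ and $S/(\Disc+2)$ on the diagonal.
Moreover, $S(0,\cdot)=R_{12}$ and $S_\xi(0,\cdot)=R_{22}-R_{11}$.
Since $\det R=1$, we have $S_\xi(0,z)^2=\Disc(z)^2-4$ whenever $S(0,z)=0$.
\item[(H3)]
The zeros of~$R_{12}$, together with the values of~$R_{22}$ at these zeros,
determine~$Q$.
\end{itemize}
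We write $y_j$ for real eigenfunctions corresponding to~$z_j$,
orthonormal in $L^2(d\xi)$.

\subsection{Quasimodes}

Put $\lambda_n:=n\pi/(2a)$.
With $\eps=(2i\lambda_n)^{-1}$, the function $\exp(i\lambda_n(u+a))A$
is annihilated by $-\partial_u^2+P-\lambda_n^2-e$ if and only if
\begin{equation}\label{transport}
  \partial_uA=\eps\,(P-\partial_u^2-e)A .
\end{equation}
We solve~(\ref{transport}) in formal series with real smooth coefficients,
\begin{equation}\label{series}
  A=\sum_{k\geq0}A_k(s,u)\,\eps^k,
  \quad
  e=\sum_{m\geq0}e_m\eps^{2m},
  \qquad
  A_k(\cdot,\pm a)=0\ \text{ for odd }k.
\end{equation}
Each~$A_k$ is obtained from the preceding ones by integration from $u=-a$,
and the free data are $\varphi_m:=A_{2m}(\cdot,-a)$.
The condition $A_1(\cdot,a)=0$ reads $T\varphi_0=e_0\varphi_0$.
For $m\geq1$, the condition $A_{2m+1}(\cdot,a)=0$ prescribes
$(T-e_0)\varphi_m-e_m\varphi_0$ in terms of earlier data.
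If $e_0$ is a simple eigenvalue of~$T$,
the Fredholm alternative thus yields all $e_m$ and~$\varphi_m$.
The solution~$A$ is unique up to a scalar series in~$\eps^2$,
and the numbers~$e_m$ are unique.

\begin{Lemma}\label{Lem.quasi}
Let $T\varphi_0=e_0\varphi_0$ with $\varphi_0\neq0$ real.
There are $\psi_n$ in the domain of~$H$ such that
$$
  \|\psi_n-\varphi_0\sin\lambda_n(u+a)\|=O(n^{-1}),
  \qquad
  \|(H-\lambda_n^2-e_0)\psi_n\|=O(n^{-2}).
$$
If $e_0$ is simple, then for every $M\geq1$
\begin{equation}\label{quasi}
  \dist\Big(\lambda_n^2+\sum_{m<M}e_m(-4\lambda_n^2)^{-m},\ \sigma(H)\Big)
  =O(n^{-2M}).
\end{equation}
\end{Lemma}
\begin{proof}
Take the imaginary part of $\exp(i\lambda_n(u+a))\sum_{k\leq2M}A_k\eps^k$.
It vanishes at $u=\pm a$ by~(\ref{series}),
and~(\ref{transport}) leaves an error $O(n^{-2M})$.
For $M=1$ we may set $\varphi_1=0$, and simplicity is not needed.
\end{proof}

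\section{Proofs}

\subsection{The width}\label{Sec.width}

Let $\varkappa$ denote the boundary curvature of a smooth bounded planar domain.
The heat trace determines the area, the perimeter, the Euler characteristic,
$\int\varkappa^2$ and $\int(\varkappa'^2+c_*\varkappa^4)$,
where $c_*$ is a universal real constant;
see~\cite{Sm} and~\cite[Sec.~2]{HZ}.
Hence a domain~$\tilde\Omega$ isospectral to $\Omega:=\Omega_a(\Gamma)$
has area~$2aL$, perimeter~$2L$ and exactly one hole.
We write $\tilde\Omega=D_1\setminus\overline{D_2}$ with Jordan domains~$D_i$,
and set
$$
  \gamma_i:=\partial D_i,\qquad \delta:=\dist(\gamma_1,\gamma_2).
$$

For $a\|\kappa\|_\infty\leq1/2$,
the two curvature integrals are bounded in terms of~$\Gamma$ alone.
Each~$\gamma_i$ has length at least $4\pi^2/\!\int\varkappa^2$.
So on~$\partial\tilde\Omega$ we have
$\|\varkappa\|_\infty^2\leq C(1+\|\varkappa'\|_2)$
and $\|\varkappa'\|_2^2\leq C(1+\|\varkappa\|_\infty^2)$.
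It follows that $|\varkappa|\leq K$ for a constant $K=K(\Gamma)$,
which we take larger than~$\|\kappa\|_\infty$.
We fix $a_0$ so that $\Omega_{a_0}(\Gamma)$ is a ring and
\begin{equation}\label{a0}
  16\,a_0LK^2\leq1 .
\end{equation}
Since $LK\geq2\pi$, this implies $a_0K<1/100$.
For $a<a_0$ we have $|\tilde\Omega|<1/(8K^2)$.
The domain contains a disc of diameter~$\delta$, so $\delta<r_0:=1/(2K)$.

The next lemma is a variant of the argument of Pestov and Ionin~\cite{PI}.

\begin{Lemma}\label{Lem.collar}
Let $\gamma$ be $\gamma_1$ or~$\gamma_2$,
and let $N$ be its normal pointing into~$\tilde\Omega$.
There is $\delta'>\delta$ such that, for all $x\in\gamma$ and $0\leq r<\delta'$,
the unique point of~$\gamma$ nearest to $x+rN(x)$ is~$x$.
\end{Lemma}
\begin{proof}
Let $G\supset\tilde\Omega$ be the Jordan domain on the Riemann sphere
bounded by~$\gamma$.
Call an open disc in~$G$ \emph{small} if its radius is at most~$r_0$.
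If $p$ is the centre of a small disc,
then $|\gamma(s)-p|^2$ is strictly convex
within arc length~$r_0$ of any contact point.
So distinct contact points are at least~$r_0$ apart along~$\gamma$.
Let $r(x)$ be the largest radius of a small disc touching~$\gamma$ at~$x$.
If $r(x)<r_0$, that disc has a second contact point.
By compactness, it suffices to show
that no disc in~$G$ of radius at most~$\delta$ has two contact points.

Suppose there is one. Its two contact radii cut~$G$ into two parts.
The connected set $G\setminus\overline{\tilde\Omega}$
consists of points at distance greater than~$\delta$ from~$\gamma$,
so it lies in one part.
The other part~$U$ is then contained in~$\tilde\Omega$.
Among the closed subarcs of $\gamma\cap\partial U$
whose ends are distinct contact points of one small disc,
choose a shortest one,~$\gamma_0$. Its length is at least~$r_0$.

We claim that $r(x)=r_0$ at every interior point~$x$ of~$\gamma_0$.
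Otherwise the largest disc at~$x$ has another contact point~$x'$,
and $x'\notin\gamma_0$ by minimality.
Its radii to $x$ and~$x'$ must then meet the radii drawn to the ends of~$\gamma_0$.
A point of a contact radius other than the centre
has a unique nearest point on~$\gamma$.
So the two discs have the same centre and coincide,
which again contradicts minimality.

The open normal segments of length~$r_0$ issuing from the interior of~$\gamma_0$
are therefore disjoint from each other and from the two original radii.
They lie in~$U$ and cover an area of at least $r_0^2/2=1/(8K^2)$.
This exceeds~$|\tilde\Omega|$, a contradiction.
\end{proof}

For a smooth bounded domain~$G$, let $w_G(\tau):=\tr\cos(\tau\sqrt{-\Delta_D^G})$.
The Poisson relation~\cite{PS} states that this distribution
is smooth near any $\tau>0$
which is not the length of a closed generalised billiard trajectory in~$\overline G$.

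\paragraph{Proof of Theorem~\ref{thm}, part~(i).}
By Lemma~\ref{Lem.collar}, the collars of width~$\delta/2$
along $\gamma_1$ and~$\gamma_2$ are embedded.
They are disjoint subsets of~$\tilde\Omega$,
and their total area is~$\delta L$ because $\int_{\partial\tilde\Omega}\varkappa=0$.
Hence $\delta\leq2a$. Suppose that $\delta<2a$.

Let $B$ be a very large disc containing~$\overline{D_1}$.
We claim that none of $\Omega$, $D_1$, $B\setminus\overline{D_2}$, $B$
has a closed generalised trajectory of length~$2\delta$.
Such a trajectory would meet the boundary.
In the last three cases it would therefore stay
in an embedded boundary collar of width~$\delta$.
In all cases it would lie in a region with metric $h^2ds^2+du^2$,
where $h\geq1/2$ and $s$ has period at least $2\pi/K$.
The tangential momentum~$p$ is continuous along generalised trajectories
and obeys Hamilton's equations~\cite[Sec.~24.3]{Ho},
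$$
  \dot s=p/h^2,\qquad \dot p=h_s\,p^2/h^3 .
$$
Thus $p$ vanishes either identically or nowhere
(the unidirectional motion familiar from track billiards~\cite{BD}).
If it vanishes nowhere, the trajectory winds around the region
and has length at least $\pi/K>2\delta$.
If it vanishes identically, the trajectory runs along a normal.
It then cannot close inside a collar,
while in~$\Omega$ its length is a multiple of $4a>2\delta$.
This proves the claim.

Since $w_{\tilde\Omega}=w_\Omega$, the even tempered distribution
$$
  w:=w_{\tilde\Omega}-w_{D_1}-w_{B\setminus\overline{D_2}}+w_B
$$
is smooth near $\pm2\delta$.
The same combination of heat traces is
$\Theta(t)=(4\pi t)^{-1/2}\langle w,\exp(-\tau^2/4t)\rangle$.
By the Feynman--Kac formula and inclusion--exclusion,
$$
  \Theta(t)=\frac1{4\pi t}\int_B\mathbb{P}_x^t
  \big(\text{the loop stays in $B$, meets $\overline{D_2}$ and leaves $D_1$}\big)\,dx,
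$$
where $\mathbb{P}^t_x$ is the law of the Brownian loop
of duration~$t$ based at~$x$, with generator~$\Delta$.

These loops have diameter at least~$\delta$,
so Schilder's theorem gives $\limsup_{t\to0}t\log\Theta(t)\leq-\delta^2$.
Now $\sqrt{4\pi t}\,\Theta(t)$ is the Laplace transform, at the point $1/(4t)$,
of the image of~$w$ under $\tau\mapsto\tau^2$.
By the Phragm\'en--Lindel\"of and Paley--Wiener theorems,
this image is supported in $[4\delta^2,\infty)$.
Being smooth near~$4\delta^2$, it vanishes there to infinite order.
Consequently,
\begin{equation}\label{flat}
  \Theta(t)=O\big(t^M\exp(-\delta^2/t)\big)\qquad\text{for every }M.
\end{equation}
On the other hand, let $x_i\in\gamma_i$ satisfy $|x_1-x_2|=\delta$.
Keep only the loops which start in~$D_2$ within distance~$t$ of~$x_2$,
and at time~$t/2$ are outside~$D_1$ within distance~$t$ of~$x_1$.
Both sets of points have area at least~$ct^2$.
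For small~$t$, the Dirichlet heat kernel of~$B$ at time~$t/2$ between them
is at least $ct^{-1}\exp(-\delta^2/2t)$.
Hence $\Theta(t)\geq ct^2\exp(-\delta^2/t)$, contradicting~(\ref{flat}).

Thus $\delta=2a$, and the two closed collars of width~$a$ cover~$\tilde\Omega$.
For $x\in\gamma_1$ and $a<r<2a$,
the point $x+rN(x)\in\tilde\Omega$ is at distance~$r$ from~$\gamma_1$,
so it is within distance~$a$ of~$\gamma_2$.
Letting $r\downarrow a$, we find $x'\in\gamma_2$ with $|x+aN(x)-x'|\leq a$.
Since $|x-x'|\geq2a$, necessarily $x'=x+2aN(x)$.
The collar of width~$2a$ along~$\gamma_1$
therefore has its boundary in~$\partial\tilde\Omega$, so it equals~$\tilde\Omega$.
In other words, $\tilde\Omega=\Omega_a(\tilde\Gamma)$,
where $\tilde\Gamma$ is parallel to~$\gamma_1$ at distance~$a$.
The perimeter shows that $\tilde\Gamma$ has length~$L$.
We note for later use that $a\|\tilde\kappa\|_\infty\leq aK/(1-aK)<1/2$.
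\qed

\subsection{The spectrum near the transverse thresholds}\label{Sec.count}

A window of fixed size around~$\lambda_n^2$
may contain eigenvalues unrelated to those of Lemma~\ref{Lem.quasi}.
We show that they cannot persist at a fixed position as $n$ varies.

\begin{Lemma}\label{Lem.count}
For almost every $a\in(0,a_0)$ the following holds.
If $e\in\Real$ has multiplicity $d\geq0$ as an eigenvalue of~$T$,
then $e$ has a neighbourhood~$U$ such that, for infinitely many~$n$,
the operator~$H$ has at most~$d$ eigenvalues in $\lambda_n^2+U$,
counted with multiplicity.
\end{Lemma}
\begin{proof}
The substitution $u=av$ turns $a^2H$ into
$$
  \hat H_a=-\partial_v^2+\hat P_a,
  \qquad
  \hat P_a=-\partial_s\,\frac{a^2}{(1-a\kappa v)^2}\,\partial_s+V_a,
$$
on the fixed space $L^2((\Real/L\Int)\times(-1,1))$.
The potential~$V_a$ is smooth, and the coefficients are holomorphic in~$a$.
Let $\|\psi\|_+^2:=\|\psi_s\|^2+\|\psi\|^2$, and let $\|\cdot\|_-$ be the dual norm.
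Since $\partial_a(a^2/h^2)=2a/h^3>0$, we have, locally uniformly in~$a$,
\begin{equation}\label{monotone}
  (\psi,\partial_a\hat H_a\psi)+c_0\|\psi\|^2\geq c\,\|\psi\|_+^2
\end{equation}
for some $c_0>0$.
It suffices to work on a compact interval $J\subset(x_1,x_2)$,
where $[x_1,x_2]\subset(0,a_0)$ is short.
Fix also a compact interval $W\subset\Real$.
Put $\mu_n:=(n\pi/2)^2$, and for $I\subset W$
let $E(I)$ be the spectral projection of~$\hat H_a$ on $\mu_n+I$.

\emph{Step 1: averaging over the width.}
For every $g\in L^2$ we claim that, uniformly in~$n$,
\begin{equation}\label{average}
  \int_J\|E(W)g\|^2\,da\leq C\|g\|_-^2 .
\end{equation}
On the closed upper half-disc with diameter $[x_1,x_2]$,
inequality~(\ref{monotone}) gives
$\mathrm{Im}\,(\psi,(\hat H_a+c_0a)\psi)\geq c\,(\mathrm{Im}\,a)\|\psi\|_+^2$.
Hence $\rho(a):=(g,(\hat H_a+c_0a-\mu_n+i)^{-1}g)$ is holomorphic there,
and $|\rho(a)|\leq C\|g\|_-^2/\mathrm{Im}\,a$.
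On the semicircle we have $|(a-x_1)(x_2-a)|=(x_2-x_1)\,\mathrm{Im}\,a$.
Cauchy's theorem therefore gives
$$
  \Big|\int_{x_1}^{x_2}(a-x_1)(x_2-a)\rho(a)\,da\Big|\leq C\|g\|_-^2 .
$$
For real~$a$ we have $-\mathrm{Im}\,\rho(a)\geq c\|E(W)g\|^2$,
and~(\ref{average}) follows.

Consider the orthonormal basis
$f_{kl}:=L^{-1/2}\exp(2\pi iks/L)\sin(l\pi(v+1)/2)$,
where $k\in\Int$ and $l\geq1$.
Let $l\neq n$ and let $n$ be large.
The identity $(\hat H_a-\mu_l)f_{kl}=\hat P_af_{kl}$ gives
$$
  \|E(W)f_{kl}\|\leq\frac{C}{n|l-n|}\,\|E(W)\hat P_af_{kl}\| .
$$
We have $\|\hat P_af_{kl}\|_-^2\leq C(1+k^2)$
on the complex disc with diameter $[x_1,x_2]$.
Apply~(\ref{average}) to each Taylor coefficient of $a\mapsto\hat P_af_{kl}$
at the centre of this disc, and sum the resulting geometric series.
Together with~(\ref{average}) for $g=f_{kl}$, this yields
\begin{equation}\label{basis}
  \int_J\|E(W)f_{kl}\|^2\,da
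  \leq C\min\Big\{\frac1{1+k^2},\ \frac{1+k^2}{n^2(l-n)^2}\Big\}.
\end{equation}
The first bound holds for $l=n$ too.
For each~$k$, the sum of the right-hand side over $l\neq n$ is at most~$C/n$.

Fix $0<\beta<1$ and let $n>\beta^{-2}$.
Let $\Pi_1$ project on the span of the~$f_{kn}$ with $|k|\leq1/\beta$,
let $\Pi_3$ project on the span of all~$f_{kl}$ with $|k|>\beta n$,
and let $\Pi_2:=1-\Pi_1-\Pi_3$. By~(\ref{basis}),
\begin{equation}\label{Pi2}
  \int_J\tr\big(E(W)\Pi_2\big)\,da\leq C\beta .
\end{equation}

\emph{Step 2: slow longitudinal motion.}
Let $I\subset W$ be a closed interval,
and let $d_a(I)$ be the number of eigenvalues of~$a^2T$ in~$I$.
By Lemma~\ref{Lem.quasi} and density,
$E(I)\,\varphi\sin(n\pi(v+1)/2)\to0$
for every~$\varphi$ orthogonal to the corresponding eigenfunctions.
Hence, for every~$a$,
\begin{equation}\label{Pi1}
  \limsup_{n\to\infty}\tr\big(E(I)\Pi_1\big)\leq d_a(I).
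\end{equation}

\emph{Step 3: fast longitudinal motion.}
This is a local form of the counting argument of~\cite{Ha,LZ}.
Let $\Lambda_i(a)$ be the ordered eigenvalues of~$\hat H_a$,
and let $\mathcal{N}_a$ be their counting function.
The~$\Lambda_i$ are continuous and piecewise analytic.
By~(\ref{monotone}) and the Hellmann--Feynman formula, for almost every~$a$,
$$
  \tr\big(E(I)\Pi_3\big)\leq\frac{C}{\beta^2n^2}
  \sum_{\Lambda_i\in\mu_n+I}(\partial_a\Lambda_i+c_0).
$$
For $[a_1,a_2]\subset J$,
$$
  \int_{a_1}^{a_2}\sum_{\Lambda_i\in\mu_n+I}\partial_a\Lambda_i\,da
  =\int_{\mu_n+I}\big(\mathcal{N}_{a_1}(x)-\mathcal{N}_{a_2}(x)\big)\,dx .
$$
Weyl's law gives $\mathcal{N}_a(x)=Lx/(2\pi a)+o(x)$,
and $\mathcal{N}_a(x)=O(x)$ uniformly on~$J$.
So the last integral is at most $C|I|(a_2-a_1)n^2+o(n^2)$,
while $\int_J\tr E(I)\,da=o(n^2)$ by dominated convergence. Thus
\begin{equation}\label{Pi3}
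  \limsup_{n\to\infty}\int_{J'}\tr\big(E(I)\Pi_3\big)\,da
  \leq C\beta^{-2}|I|\,|J'|
\end{equation}
for all intervals $J'\subset J$, and by covering for all compact $J'\subset J$.

\emph{Step 4: conclusion.}
For an integer $q\geq1$, consider the intervals $I_p:=[p/q,(p+2)/q]$, $p\in\Int$,
contained in~$W$.
Let $Z_{q,p}$ be the Borel set of those $a\in J$ for which
$\liminf_n\tr E(I_p)\geq d_a(I_p)+1$, and let $Z_q:=\bigcup_pZ_{q,p}$.
Choose disjoint compact sets $J_p\subset Z_{q,p}$ with $\sum_p|J_p|\geq|Z_q|/2$.
By~(\ref{Pi1}), Fatou's lemma, (\ref{Pi2}) and~(\ref{Pi3}),
$$
  \frac{|Z_q|}2
  \leq\liminf_{n\to\infty}\sum_p\int_{J_p}\tr\big(E(I_p)(\Pi_2+\Pi_3)\big)\,da
  \leq C\beta+\frac{C}{\beta^2q} .
$$
Since $\beta$ is arbitrary, $|Z_q|\to0$.
If the assertion fails for some $a\in J$ and some~$e$
with $a^2e$ in the interior of~$W$, then $a\in Z_q$ for all large~$q$.
Such~$a$ form a null set, and countably many $J$ and~$W$ suffice.
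\end{proof}

Let $Z$ be the exceptional set of Lemma~\ref{Lem.count}.
If Assumption~\ref{Ass} holds, we add to~$Z$ those~$a$
for which $T$ has a multiple periodic or antiperiodic eigenvalue.
There are only countably many of them.
Indeed, $T$ depends analytically on~$a$ for $|a|\,\|\kappa\|_\infty<1$,
and at $a=0$ it is the operator of Assumption~\ref{Ass}(ii).

\paragraph{Proof of Theorem~\ref{thm}, part~(ii).}
Let $e$ be an eigenvalue of~$\tilde T$ of multiplicity~$\tilde d$,
and let $U$ be any neighbourhood of~$e$.
By Lemma~\ref{Lem.quasi} applied to~$\tilde\Omega$,
the common spectrum has at least~$\tilde d$ eigenvalues in $\lambda_n^2+U$
for all large~$n$.
By Lemma~\ref{Lem.count}, $\sigma(\tilde T)\subset\sigma(T)$ with multiplicities.

The asymptotics in~(H1) now give $\dist(kX/\tilde X,\Int)\to0$ as $k\to\infty$,
so $X/\tilde X$ is an integer.
Both periods lie in $[\sqrt3L/2,L]$, hence $X=\tilde X$.
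For large~$k$, both operators have exactly $2k+1$ eigenvalues
below $(2\pi(k+\frac12)/X)^2$. The inclusion is therefore an equality.
\qed

\subsection{The high-order corrections}\label{Sec.late}

Define $t_m$ by $(x-\tanh x)/x^3=\sum_{m\geq0}t_mx^{2m}$,
so that $(-1)^mt_m>0$. Put
$$
  g_m:=\tfrac14\,|t_m|\,a^{2m+2}F^{2m+5/2},
  \qquad
  d\nu_m:=g_m\,(\kappa^{(2m+1)})^2\,ds,
$$
and let $|\nu_m|$ be the total mass of~$\nu_m$.

\begin{Lemma}\label{Lem.late}
There is a universal sequence $C_m\geq1$ with the following property.
Take any ring and any simple eigenvalue~$e_0$ of~\emph{(\ref{Hill})},
with real normalised eigenfunction~$y$.
Then for all sufficiently large~$m$ we have $C_m^{-1}\leq g_m\leq C_m$ and
\begin{equation}\label{late}
  \Big|(-1)^me_m-\int y^2\,d\nu_m\Big|\leq\frac{|\nu_m|}m+C_m .
\end{equation}
\end{Lemma}
\begin{proof}
The problem (\ref{transport})--(\ref{series}) makes sense
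for any smooth periodic~$\kappa$ with $a\|\kappa\|_\infty<1$,
and we work in this generality.
A \emph{local expression} is a polynomial in $e,\kappa',\kappa'',\dots$
whose coefficients are universal smooth functions of $a$ and~$\kappa$,
and of~$u$ where it occurs.
We give $\kappa^{(k)}$ weight~$k$, $e$ weight~$2$ and $\partial_s$ weight~$1$.

\emph{Step 1: reduction to a first-order system.}
Let $\varphi:=A(\cdot,-a)$, a series in~$\eps^2$.
Iterating~(\ref{transport}) gives $A=\sum_k\eps^k\mathcal{A}_k\varphi$, where
$$
  \mathcal{A}_0=1,\qquad
  \mathcal{A}_{k+1}=\int_{-a}^u(P-\partial_u^2-e)\mathcal{A}_k\,du .
$$
Each~$\mathcal{A}_k$ is a differential operator in~$s$
with local coefficients and total weight at most~$2k$.
The condition at $u=a$ is $\sum_m\eps^{2m}\mathcal{A}_{2m+1}\varphi=0$,
and there $\mathcal{A}_1=2a(T-e)$.
For the series $\hat y:=F^{1/4}\varphi$ it becomes
$$
  \hat y_{\xi\xi}=(Q-e)\hat y+\sum_{m\geq1}\eps^{2m}\mathcal{B}_m\hat y,
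$$
with operators~$\mathcal{B}_m$ of total weight at most $4m+2$.
By substituting this equation into its own right-hand side, order by order in~$\eps$,
we remove from that side all derivatives of~$\hat y$ beyond the first.
The weight bounds are preserved.
Thus $Y:=(\hat y,\hat y_\xi)^{\mathsf T}$ is a periodic formal solution of
\begin{equation}\label{system}
  \frac{dY}{ds}=\sum_{m\geq0}\eps^{2m}M_m\,Y,
  \qquad
  M_0=F^{-1/2}\begin{pmatrix}0&1\\Q-e&0\end{pmatrix},
  \qquad M_m\in\mathcal{M}_{4m+1}.
\end{equation}
Here $\mathcal{M}_w$ is the class of $2\times2$ matrices
whose $(i,j)$ entry is a local expression of weight at most $w+i-j$.
Note that $\mathcal{M}_w\mathcal{M}_{w'}\subset\mathcal{M}_{w+w'}$
and $\partial_s\mathcal{M}_w\subset\mathcal{M}_{w+1}$.

\emph{Step 2: a normal form.}
Let $m\geq1$ and $G\in\mathcal{M}_{4m}$.
The substitution $Y=(1+\eps^{2m}G)Y_{\mathrm{new}}$
preserves the form~(\ref{system}) and the matrices $M_0,\dots,M_{m-1}$.
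It replaces $M_m$ by $M_m-G'+[M_0,G]$.
Consider a monomial of~$M_m$ which is linear
in its highest derivative~$\kappa^{(p)}$, where $p\geq2$.
It has the form $f\,(\kappa^{(p-1)})^q\kappa^{(p)}$,
with $f$ involving only derivatives of order at most $p-2$.
Let $G$ have the single entry $f\,(\kappa^{(p-1)})^{q+1}/(q+1)$,
in the same position.
This removes the monomial from~$M_m$
and creates there only derivatives of order less than~$p$.

Proceeding downwards in~$p$ and upwards in~$m$, we may assume the following:
in every monomial of every~$M_m$, either no derivative beyond~$\kappa'$ occurs,
or the highest derivative occurs at least twice.
A monomial of~$M_m$ with derivative factors $\kappa^{(k_1)},\dots,\kappa^{(k_q)}$
then has all $k_i\leq2m+1$. It also has $\sum_i(k_i-1)\leq4m-1$,
with one exception: a term
\begin{equation}\label{top}
  \hat g_m(a,\kappa)\,(\kappa^{(2m+1)})^2
  \qquad\text{in the $(2,1)$ entry.}
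\end{equation}

\emph{Step 3: estimates.}
In this step, constants depend only on~$m$ and on an upper bound~$b_*$ for
$$
  a,\quad a^{-1},\quad L,\quad L^{-1},\quad \|\kappa\|_{C^3},\quad \|F\|_\infty,
  \quad |e_0|,\quad |\Disc'(e_0)|^{-1}.
$$
The last quantity is finite because $e_0$ is simple.
Put $W_m:=1+\|\kappa^{(2m+1)}\|_{L^2}$.
The Gagliardo--Nirenberg inequality for~$\kappa'$ gives
$\|\kappa^{(l+1)}\|_{L^{4m/l}}\leq CW_m^{l/(2m)}$ for $0\leq l\leq2m$.
We measure polynomials in~$e$ by the $L^1$ norms of their coefficients.
By H\"older's inequality, each monomial of~$M_m$ other than~(\ref{top})
has norm at most $CW_m^{2-1/(2m)}$, and $\|M_m\|\leq CW_m^2$.

Let $R(e,\eps)$ be the formal transfer matrix of~(\ref{system}) over one period.
Since $Y$ is periodic, the series~$e$ solves $\det(R(e,\eps)-1)=0$.
At $\eps=0$ this determinant is $2-\Disc(e)$, which has a simple zero at~$e_0$.
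Expand $R(e,\eps)$ in its Dyson series and solve for~$e$ order by order.
We find that $e_m$ is a term linear in~$M_m$ plus a remainder bounded by
$$
  C\sum_{q\geq2}\ \sum_{\substack{i_1+\dots+i_q=m\\ i_1,\dots,i_q\geq1}}
  \|M_{i_1}\|\cdots\|M_{i_q}\| .
$$
By first-order perturbation theory, the linear term is
$\int(-y_\xi,y)\,M_m|_{e=e_0}\,(y,y_\xi)^{\mathsf T}ds$.
The remainder is absent for $m=1$.
For $m\geq2$, interpolation with~$\|\kappa'''\|_{L^2}$ gives
$W_i\leq CW_m^{(i-1)/(m-1)}$, so the remainder is at most $CW_m^{2-2/(m-1)}$.
Altogether,
\begin{equation}\label{tame}
  \Big|e_m-\int\hat g_m\,(\kappa^{(2m+1)})^2y^2\,ds\Big|\leq C\,W_m^{2-1/(2m)} .
\end{equation}

\emph{Step 4: the coefficient~$\hat g_m$.}
Take $L=2\pi$, $\kappa=\kappa_0+\beta\cos ks$ with constant~$\kappa_0$
and integer $k\geq1$, and let $e_0$ be the lowest eigenvalue.
Write $e^{[2]}=\sum_me_m^{[2]}\eps^{2m}$ for the coefficient of~$\beta^2$ in~$e$.
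In this step $F$ is evaluated at~$\kappa_0$.
In the normal form, the terms of $M_0,\dots,M_m$ of order~$\beta$ are~$O(k)$.
Those of order~$\beta^2$ are $O(k^{4m})$, apart from~(\ref{top}).
Since $y^2=F^{1/2}/L$ at $\beta=0$, the expansion of Step~3 gives, for $m\geq1$,
\begin{equation}\label{test1}
  e_m^{[2]}=\tfrac12\,\hat g_m(a,\kappa_0)F^{1/2}k^{4m+2}+O(k^{4m}).
\end{equation}

We now compute the same leading term from~(\ref{transport}),
normalising $A(\cdot,-a)$ to have mean~$1$.
Put $\zeta:=\eps k^2$, and consider the equations for the terms of~$A$
of orders $1$ and~$\beta$, and for the $s$-mean of the term of order~$\beta^2$.
In them, $\eps\partial_u^2$, $\eps\kappa^2/(4h^2)$ and $\eps\,e|_{\beta=0}$
are $O(k^{-2})$ at each order in~$\zeta$.
As $k\to\infty$, the equations therefore tend to those for
\begin{equation}\label{paraxial}
  \partial_uA=\eps\,(P^\circ-\beta^2e^{[2]})A,
  \qquad A=1+\beta\,b(u)\cos ks+O(\beta^2).
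\end{equation}
The limiting recursion is uniquely solvable,
so the coefficients of $b$ and of~$\eps e^{[2]}$, as series in~$\zeta$,
converge to those given by~(\ref{paraxial}).

Let $h_0:=1-\kappa_0u$ and $\tau:=u/h_0$.
Then $d\tau=du/h_0^2$, and $\tau$ ranges over an interval $|\tau-\tau_0|\leq aF$.
The symmetric operator~$P^\circ$ annihilates
$\omega:=(h/h_0)^{1/2}=1-\frac12\beta\tau\cos ks+O(\beta^2)$.
Hence the terms of order~$\beta$ in~(\ref{paraxial}) give
$db/d\tau=\zeta(b+\tau/2)$.
The solution whose odd part in~$\zeta$ vanishes at both ends is
$$
  b=-\frac\tau2+\frac1{2\zeta}
  \Big(\frac{\exp(\zeta(\tau-\tau_0))}{\cosh x}-1\Big),
  \qquad x:=aF\zeta .
$$
Writing $\langle\cdot\rangle$ for the mean over~$s$, we also have
$\partial_u\langle\omega A\rangle
=\langle\omega_uA\rangle-\eps\beta^2e^{[2]}\langle\omega A\rangle$.
Take the odd part in~$\zeta$ and integrate over~$u$.
The left-hand side gives zero, and at order~$\beta^2$ we obtain
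$$
  2a\,\eps\,e^{[2]}=-\frac14\int b_{\mathrm{odd}}\,d\tau
  =\frac{x-\tanh x}{4\zeta^2}.
$$
Thus $k^{-4m-2}e_m^{[2]}\to\frac18t_ma^{2m+2}F^{2m+3}$.
(For $m=0$ this recovers the coefficient $1/12$ in~(\ref{Hill}).)
Comparison with~(\ref{test1}) gives $\hat g_m=(-1)^mg_m$.

Finally, $C^{-1}\leq g_m\leq C$, so $W_m^2\leq C(1+|\nu_m|)$.
By Young's inequality, the right-hand side of~(\ref{tame})
is at most $|\nu_m|/m+C$.
Let $C_m\geq1$ exceed these constants for the choice $b_*=m$.
For a given ring and eigenvalue, this choice is admissible for all large~$m$.
\end{proof}

\subsection{The curvature}\label{Sec.curv}

The last ingredient is a rigidity property of isospectral Hill operators.

\begin{Lemma}\label{Lem.hull}
Let $Q,\tilde Q$ be smooth real $X$-periodic potentials
with the same periodic spectrum.
Assume that all periodic and antiperiodic eigenvalues of~$Q$ are simple.
Suppose that for every~$\xi$ there is a finite positive measure~$\pi_\xi$
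on $\Real/X\Int$ such that
\begin{equation}\label{hull}
  y_j(\xi)^2=\int\tilde y_j(\eta)^2\,d\pi_\xi(\eta)
  \qquad\text{for all }j\geq0.
\end{equation}
Then $\tilde Q(\xi)=Q(\xi_0\pm\xi)$ for some~$\xi_0$ and some choice of sign.
\end{Lemma}
\begin{proof}
By~(H1), $\tilde\Disc=\Disc$.
Divide~(\ref{hull}) by $z_j-z$, where $z<z_0$, and sum over~$j$.
By~(H2) and analyticity,
\begin{equation}\label{hullS}
  S(\xi,z)=\int\tilde S(\eta,z)\,d\pi_\xi(\eta)
  \qquad\text{for all }z\in\mathbb{C}.
\end{equation}
As $z\to-\infty$, both Green functions on the diagonal
are uniformly asymptotic to $1/(2\sqrt{-z})$.
So each~$\pi_\xi$ is a probability measure.

Let $z_*$ be the lowest antiperiodic eigenvalue.
It is simple for both potentials.
By~(H2), $S(\cdot,z_*)$ and $\tilde S(\cdot,z_*)$
are non-zero multiples of the squared eigenfunctions.
Each therefore has constant sign and exactly one zero per period, of order two.
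Translate the potentials so that both zeros are at the origin,
and let $\eta$ range over $[-X/2,X/2)$.
Then~(\ref{hullS}) at $z=z_*$ gives $\int\eta^2\,d\pi_\xi=O(\xi^2)$.
Hence $\pi_0$ is the unit mass at~$0$,
and $\xi^{-1}\int\eta\,d\pi_\xi$ has a finite limit~$\alpha$
along some sequence $\xi\to0$.
Taylor's formula in~(\ref{hullS}) now yields
$$
  S(0,z)=\tilde S(0,z),\qquad S_\xi(0,z)=\alpha\,\tilde S_\xi(0,z)
  \qquad\text{for all }z.
$$
At the zeros of $S(0,\cdot)$, the two derivatives have equal squares by~(H2).
So either they vanish at all these zeros, or $\alpha=\pm1$.
If $\alpha=-1$, we replace $\tilde Q(\xi)$ by $\tilde Q(-\xi)$,
which replaces $\tilde S(\xi,z)$ by $\tilde S(-\xi,z)$.
In every case $R_{12}=\tilde R_{12}$,
and $R_{22}=\frac12(\Disc+S_\xi(0,\cdot))$ agrees with~$\tilde R_{22}$
at the zeros of~$R_{12}$. By~(H3), $Q=\tilde Q$.
\end{proof}

\paragraph{Proof of Theorem~\ref{thm}, part~(iii).}
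By part~(ii) and the definition of~$Z$,
the operators $T$ and~$\tilde T$ have the same eigenvalues~$z_j$, all simple.
Let $e_{j,m}$ and $\tilde e_{j,m}$ be the coefficients~(\ref{series})
which start from~$z_j$.
By Lemma~\ref{Lem.count}, there is a neighbourhood~$U$ of~$z_j$
such that $\lambda_n^2+U$ contains at most one eigenvalue for infinitely many~$n$.
For large such~$n$, formula~(\ref{quasi}) for the two rings
approximates one and the same eigenvalue to all orders. Hence
\begin{equation}\label{equal}
  e_{j,m}=\tilde e_{j,m}\qquad\text{for all }j,m\geq0.
\end{equation}

Fix an open arc~$I$ and let $m\to\infty$ through values satisfying~(\ref{conc}).
Since $C_m^{-1}\leq g_m\leq C_m$, we have
$$
  C_m\leq|\nu_m|/m,\qquad \nu_m(I^c)\leq|\nu_m|/m .
$$
Apply Lemma~\ref{Lem.late} to both rings.
By~(\ref{equal}), for each~$j$ and all large such~$m$,
$$
  \Big|\int y_j^2\,d\nu_m-\int\tilde y_j^2\,d\tilde\nu_m\Big|
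  \leq\frac{3|\nu_m|+|\tilde\nu_m|}m .
$$
Since $\tilde y_0^2$ has a positive minimum,
the case $j=0$ shows that $|\tilde\nu_m|=O(|\nu_m|)$.
Divide by~$|\nu_m|$ and pass to weak limits along a subsequence.
We obtain a probability measure~$\nu$ on~$\overline I$
and a finite positive measure~$\tilde\nu$ such that
$\int y_j^2\,d\nu=\int\tilde y_j^2\,d\tilde\nu$ for all~$j$.
The mass of~$\tilde\nu$ is at most $\max y_0^2/\min\tilde y_0^2$.
Shrinking~$I$ to any given point and taking one more weak limit,
we arrive at~(\ref{hull}).

By Lemma~\ref{Lem.hull}, $\tilde Q=Q$
after a translation and possibly a reflection of~$\xi$.
By Lemma~\ref{Lem.theta}, $|\tilde\theta|=|\theta|$.
Both functions are smooth and the zeros of~$\theta$ are simple,
so $\tilde\theta=\theta$ or $\tilde\theta=-\theta$.
Since $ds=\cosh\theta\,d\xi$ and $a\kappa=\tanh\theta$,
the two curvatures agree as functions of arc length, up to a global sign.
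The curves are therefore congruent.
The remaining assertions of the theorem follow from Lemma~\ref{Lem.generic}.
\qed

\subsection{Symmetric rings}\label{Sec.sym}

Along a deformation, continuity can take the place of Lemma~\ref{Lem.count}.
This use of quasimodes follows Popov and Topalov~\cite{PT}.

\paragraph{Proof of Theorem~\ref{thm.rigid}.}
By Theorem~\ref{thm}(i), $\Omega^t=\Omega_a(\Gamma^t)$
for a continuous family of symmetric curves of length~$L$.
We measure arc length from a point of~$\Gamma^t$ on the axis,
chosen continuously in~$t$. Then the potentials~$Q^t$ are even.

By Lemma~\ref{Lem.quasi}, all periodic eigenvalues of all~$Q^t$ belong to the set
$$
  \big\{e\in\Real\ \big|\ \dist(\lambda_n^2+e,\sigma(H))=O(n^{-2})\big\}.
$$
By Weyl's law, a window of fixed size around~$\lambda_n^2$
contains $o(n^2)$ eigenvalues of~$H$, so this set has measure zero.
The periodic eigenvalues are continuous in~$t$, hence constant.
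By~(H1), $X$ and~$\Disc$ are constant too.

Since $Q^t$ is even, $S^t_\xi(0,\cdot)=0$.
By~(H2), $R^t_{22}=\Disc/2$,
and the zeros of~$R^t_{12}$ lie in the discrete set $\{\Disc^2=4\}$.
These zeros are the Dirichlet eigenvalues on $[0,X]$,
so they are continuous in~$t$ and therefore constant.
By~(H3), $Q^t=Q^0$, and Lemma~\ref{Lem.theta} gives $|\theta^t|=|\theta^0|$.
Continuity in~$t$ forces $\theta^t=\theta^0$,
so all the curves have the same curvature.
\qed

\end{document}
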